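\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\sop}{\mathsf s}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator*{\colim}{colim}

\title{Isotropic and numerical equivalence in all bidegrees}
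\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vishik showed that, over a flexible field, isotropic Chow groups and Morava K-theories agree with their numerical versions. We extend this from cycles to the whole bigraded theories. For every non-zero invariant ideal $J$ of the Lazard ring, the $J$-isotropic algebraic cobordism of a smooth projective variety is concentrated in bidegrees $(2i,i)$, where it is cobordism modulo $J$-numerical equivalence. Hence, at every prime, isotropic motivic cohomology is the numerical Chow ring tensored with an exterior algebra. This proves Vishik's conjecture that Homs between compact isotropic motives are finite. We also determine exactly which torsion free theories, that is, free theories with torsion coefficient ring, have equal isotropic and numerical versions.
\end{abstract}

\section{Introduction}

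Isotropic localisation simplifies a motivic category by annihilating anisotropic varieties. Killing in $DM(k;\FF_p)$ the varieties all of whose closed points have degree divisible by $p$, one obtains Vishik's \emph{isotropic motivic category} $DM(k/k;\FF_p)$ \cite{Iso}. It is expected to be small when $k$ is \emph{flexible}, that is, of the form $k_0(t_1,t_2,\ldots)$. Throughout the paper, $k$ is flexible of characteristic zero.

\begin{conjecture}[{\cite[Conjecture 5.6]{V}}]\label{conj}
For compact objects $U,V$ of $DM(k/k;\FF_p)$, the group $\operatorname{Hom}(U,V)$ is finite.
\end{conjecture}

This is a question about the isotropic motivic cohomology $H^{a,b}_{iso}(X;\FF_p)$ of smooth projective varieties. The main result of \cite{V} answers it on the line $a=2b$, where the groups are the numerical Chow groups $\Ch^b_{Num}(X)$ with $\FF_p$-coefficients. Away from this line, the cohomology of a point was computed for $p=2$ in \cite[Theorem 3.7]{Iso}, using Pfister quadrics. From that computation Tanania deduced the homotopy groups of the isotropic Brown--Peterson spectrum at the prime $2$ \cite{Tan}. We treat all varieties and all primes.

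\begin{theorem}\label{thm-H}
For every prime $p$ and every smooth projective $X/k$, there is a ring isomorphism
$$
H^{*,*}_{iso}(X;\FF_p)\cong\Ch^*_{Num}(X)\otimes\Lambda_{\FF_p}(r_0,r_1,\ldots),
\qquad r_i\in H_{iso}^{1-2p^i,\,1-p^i}(\Spec k;\FF_p).
$$
Conjecture \ref{conj} holds for all primes.
\end{theorem}

As in \cite{V}, the right generality is that of an invariant ideal. Let $J$ be a non-zero invariant ideal of the Lazard ring $\LL$, and put $Q=\LL/J$ and $Q^*=\Omega^*\otimes_\LL Q$. Let $MGL_{iso}$ be the localisation of the cobordism spectrum obtained by annihilating the $Q$-anisotropic varieties. Our main result is the following.

\begin{theorem}\label{main}
For every smooth projective $X/k$,
$$
MGL_{iso}^{a,b}(X)=
\begin{cases} Q^b_{Num}(X),& a=2b,\\ 0,& a\neq 2b.\end{cases}
$$
\end{theorem}

The case $a=2b$ is \cite[Theorem 4.8]{V}, with $\LL$ in place of $BP$. The new assertion is the vanishing for $a<2b$. It identifies the whole category of compact $MGL_{iso}$-modules, and not only its heart: this is the bounded homotopy category of numerical $Q$-motives (Corollary \ref{cor-cat}). It also computes the bigraded isotropic Morava K-theories of all heights (Corollary \ref{cor-K}).

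Even on the line $a=2b$, isotropic and numerical equivalence do not agree for every theory. Vishik showed in \cite{Vpp} that they differ for $\CH^*/p^r$, $r>1$, and asked in \cite[Section 2]{VBP} when they coincide. Our constructions answer this for free theories. The torsion assumption below is needed for anisotropic varieties to exist \cite[Remark 2.4]{V}.

\begin{theorem}\label{thm-free}
Let $A$ be a graded $\LL$-algebra killed by a positive integer, let $A^*=\Omega^*\otimes_\LL A$, and let $J$ be the largest invariant ideal mapping to zero in $A$. Then $A^*_{iso}=A^*_{Num}$ over $k$ if and only if the map $(I/J)\otimes_\LL A\to A$ is injective for every invariant ideal $I\supset J$.
\end{theorem}

The proof of Theorem \ref{main} uses no symbols or norm varieties. It rests on two constructions with generic sections. The first, Proposition \ref{small}, refines the proof of \cite[Theorem 4.8]{V}; the use of a Grassmannian and a blow-up there is Vishik's. The second, Proposition \ref{hull}, concerns the generic hypersurface through a given subscheme. This device goes back to Colliot-Th\'el\`ene and Levine (see \cite[Section 2]{VPS}) and also appears in \cite{Vpp}. The new step is to apply these constructions to diagrams of varieties, which turns numerical vanishing into coherent null-homotopies and makes weight spectral sequences degenerate.

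\section{Isotropic cobordism}

\subsection{Numerical equivalence}

Varieties need not be connected. Let $\Omega^*$ be the algebraic cobordism of Levine--Morel \cite{LM}. For $X$ smooth and projective, write $\deg:\Omega_*(X)\to\LL$ for the push-forward, and put $\la x,y\ra=\deg(xy)$.

Let $\sop:\Omega^*\to\Omega^*[b_1,b_2,\ldots]$ be the total Landweber--Novikov operation, and let $\sop'=\sop\cdot\operatorname{Td}$ be its homological version; see \cite[Sections 3.1 and 4.2]{V}. Both have constant term the identity, and their other coefficients lower dimension. Since $\sop$ is multiplicative and $\sop'$ commutes with push-forwards,
\begin{equation}\label{RR}
\sop\la x,y\ra=\la \sop'x,\sop y\ra .
\end{equation}
A \emph{Chern polynomial of $Y$} is an integral polynomial in the Chern classes of $T_Y$. For $f:Y\to X$, the coefficients of $\sop'(f_*1)$ span the same group as the classes $f_*\gamma$, with $\gamma$ a Chern polynomial of $Y$.

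An ideal of $\LL$ is \emph{invariant} if it is homogeneous and stable under the coefficients of $\sop$. For example, $\deg\Omega_*(X)$ is invariant. Fix a non-zero invariant ideal $J$. It contains the Chern numbers of its elements, so we may fix a positive integer $n\in J$. We write $\equiv$ for congruence modulo $n$.

\begin{definition}[\cite{V}]
A class $x\in\Omega^*(X)$ is \emph{numerically trivial}, written $x\sim0$, if $\la x,y\ra\in J$ for all $y\in\Omega^*(X)$. The quotient of $\Omega^*(X)$ by these classes is $Q^*_{Num}(X)$, which we abbreviate to $h(X)$. The variety $X$ is \emph{anisotropic} if $1\sim 0$, that is, if $\deg\Omega_*(X)\subset J$.
\end{definition}

By the projection formula, numerical triviality is preserved by pull-backs, push-forwards and multiplication by any class. For a free theory $A^*=\Omega^*\otimes_\LL A$, numerical triviality and anisotropy are defined in the same way, by the vanishing of the $A$-valued pairing. The group $A^*_{iso}(X)$ is the quotient of $A^*(X)$ by push-forwards from $A$-anisotropic varieties.

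\begin{lemma}[cf.\ {\cite[Proposition 4.1]{V}}]\label{LN}
The operation $\sop'$ descends to $h(X)$. In particular, if $f:Y\to X$ satisfies $f_*1\sim0$, then $f_*\gamma\sim0$ for all Chern polynomials $\gamma$ of $Y$.
\end{lemma}

\begin{proof}
Let $x\sim0$. The coefficient of $b^\omega$ in (\ref{RR}) gives
$\sum_{\omega_1+\omega_2=\omega}\la\sop'_{\omega_1}x,\sop_{\omega_2}y\ra\in J$ for all $y$. Induction on $\omega$ shows that $\sop'_\omega x\sim0$.
\end{proof}

A \emph{large power} of a line bundle $L$ means $L^{n^a}$, with $a$ as large as needed. The series $[n](x)$ has no linear term modulo $n$. So $c_1(L^{n^a})\equiv0$ on smooth varieties of dimension less than $2^a$, and twisting by a large power does not change Chern classes modulo $n$ (cf.\ \cite[Lemma 4.9]{V}).

\subsection{The isotropic localisation}

We regard $SH(k)$ and its module categories as stable $\infty$-categories, so limits and colimits in them are homotopy ones. Write $X_+$ for the suspension spectrum of $X$, and put
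$$
N\{i\}=\Sigma^{2i,i}N,\qquad \Pi_jN=\textstyle\bigoplus_i\pi_{2i+j,i}N .
$$
We use the following standard facts.
\begin{itemize}
\item For smooth $X$, $MGL^{2b,b}(X)=\Omega^b(X)$ as oriented theories, and $MGL^{a,b}(X)=0$ for $a>2b$. The module $MGL\wedge MGL$ is a sum of twists $MGL\{i\}$ \cite{Lev,Hoy}.
\item The objects $X_+\{i\}$, with $X$ smooth projective, are dualisable compact generators of $SH(k)$ \cite{RO}. In $MGL$-modules one has Thom isomorphisms, Gysin maps, and the projective bundle and blow-up formulas, and the dual of $MGL\wedge X_+$ is its twist by $\{-\dim X\}$ \cite{Deg}.
\item The functor $X\mapsto X_+$ extends to schemes of finite type and satisfies cdh descent. In particular, it sends abstract blow-up squares, including those given by closed covers, to push-outs \cite{Voe,CD}.
\end{itemize}

Let $Y_\infty$ be the disjoint union of all anisotropic varieties, up to isomorphism, and let $\Upsilon$ be the cofibre of the map $\check C(Y_\infty)_+\to\one$ from its \v Cech nerve. This is an idempotent algebra, and $\Upsilon\wedge-$ is the localisation annihilating anisotropic varieties \cite{Iso,DV}. Put
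$$
E=MGL_{iso}=\Upsilon\wedge MGL,\qquad M(X)=E\wedge X_+ .
$$
We write $M(X,D)$ for the cofibre of $M(D)\to M(X)$, and $\wt M(X)=M(X,o)$ if $X$ has a base point $o$.

The spectrum $\Upsilon$ is built from $\one$ by attaching the cells $\Sigma^s(Y_\infty^s)_+$, $s\geq1$. So for smooth projective $X$,
\begin{equation}\label{conn}
\Pi_{j}M(X)=0\quad(j<0),\qquad
\Pi_0M(X)=\operatorname{coker}\Big(\bigoplus_{Y\text{ anisotropic}}\Omega_*(X\times Y)\to\Omega_*(X)\Big).
\end{equation}
By duality, Theorem \ref{main} says that $\Pi_0M(X)=h(X)$ and $\Pi_jM(X)=0$ for $j>0$.

\section{Generic sections}

Flexibility enters through the following lemma; compare \cite[Proposition 4.5]{V}.

\begin{lemma}\label{gen}
Let $V$ be a vector bundle of rank $e$ on a smooth projective variety $G$, and let $\mathfrak d\subset H^0(G,V)$ be a subspace generating $V$ outside a closed subset $B$. Let $g_i:G_i\to G$ be finitely many morphisms from smooth projective varieties, and put $B_i=g_i^{-1}(B)$. Then every dense open subset of $\mathfrak d$ contains a $k$-point $s$ with the following property. If $Y_i$ is the zero scheme of $g_i^*s$, then $Y_i\setminus B_i$ is smooth of codimension $e$, and $\Omega^*(G_i)\to\Omega^*(Y_i\setminus B_i)$ is surjective.
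\end{lemma}

\begin{proof}
The data, including the open subset and a basis $s_1,\ldots,s_r$ of $\mathfrak d$, involve only finitely many of the variables $t_l$. So they descend to a subfield $k'$ with $k=k'(u_1,\ldots,u_r)$ purely transcendental. Take $s=\sum u_ls_l$.

Over $k'$, the incidence variety in $(G_i\setminus B_i)\times\mathfrak d$ is a vector bundle over $G_i\setminus B_i$. Its generic fibre over $\mathfrak d$ is $Y_i\setminus B_i$, which is therefore smooth of codimension $e$. Restriction to an open subset, pull-back to a vector bundle and restriction to a generic fibre are all surjective on $\Omega^*$.
\end{proof}

Our first construction replaces a representative of a cobordism class by one that carries as few cycles as possible.

\begin{proposition}\label{small}
Let $f:Y\to Z$ be a morphism of smooth projective varieties, with $Y$ equidimensional. Let $X'$ be smooth projective and $c\in\Omega^*(Z\times X')$. Suppose that $c\cdot(f_*\gamma\times1)\sim0$ for all Chern polynomials $\gamma$ of $Y$. Then there is a morphism $g:W\to Z$ from a smooth projective variety such that
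$$
g_*1\equiv-f_*1\qquad\text{and}\qquad (g\times id)^*c\sim0\ \text{ on }W\times X'.
$$
\end{proposition}

\begin{proof}
We may assume that $Z$ is connected. Let $L$ be a large power of an ample line bundle on $Y$. It embeds $Y$ in some $\PP^m$, and $T_Y\otimes L$ is the pull-back of the tautological quotient bundle under a morphism to a Grassmannian $Gr$. We obtain a closed embedding
$$
i:Y\to Z_1=Z\times Gr\times\PP^m,
$$
of codimension $e$ and with normal bundle $N$. Modulo $n$, the image of $\Omega^*(Z_1\times X')$ in $\Omega^*(Y\times X')$ is generated over $\Omega^*(Z\times X')$ by Chern polynomials of $Y$. So, denoting pull-backs of $c$ by the same letter,
\begin{equation}\label{cY}
c\cdot(i_*1\times1)\sim0\quad\text{on }Z_1\times X'.
\end{equation}
Let $\mathcal S$ be the tautological subbundle on $Gr$. After enlarging $m$, we can form a bundle $V=T_{Z\times Gr}\oplus\mathcal S\oplus O^l$ of rank $e$ on $Z_1$, with $l>0$. Then $c_e(V)=0$, and the Chern classes of $i^*V$ and $N$ are congruent.

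Let $\pi:Z_2\to Z_1$ be the blow-up of $Y$, let $j:D\to Z_2$ be the exceptional divisor, and put $x=j_*1=c_1(O(D))$. As in \cite[Lemma 4.10]{V}, we have
\begin{equation}\label{euler}
\pi^*i_*1\equiv-c_e(V(-D)).
\end{equation}
Indeed, $c_e(V)-c_e(V(-D))=x\,\Phi(V,x)$ for a universal power series $\Phi$ in $x$ and the Chern classes of $V$. On $D$, the class $x$ is a Chern root of $N$, so $\Phi(N,x)=c_{e-1}(N/O_D(D))$. By the excess intersection formula, $\pi^*i_*1=j_*\Phi(N,x)\equiv x\,\Phi(V,x)$. Moreover, $\pi_*\pi^*i_*1\equiv i_*1$, because $\pi_*1-1$ comes from $Y$ and $c_e(N)\equiv0$.

Twist $V(-D)$ by a large power of an ample line bundle to make it globally generated. Lemma \ref{gen} gives a section with smooth zero scheme $W$ of codimension $e$ such that $\Omega^*(Z_2\times X')\to\Omega^*(W\times X')$ is surjective. By (\ref{euler}), $[W]\equiv-\pi^*i_*1$, so the projection $g:W\to Z$ satisfies $g_*1\equiv-f_*1$. For $a\in\Omega^*(Z_2\times X')$ we have
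$$
\la c|_{W\times X'},a|_{W\times X'}\ra\equiv-\la c\cdot(i_*1\times1),(\pi\times id)_*a\ra\in J
$$
by (\ref{cY}). Every class on $W\times X'$ is the restriction of such an $a$.
\end{proof}

\begin{corollary}\label{heart}
For smooth projective $X$, we have $\Pi_0M(X)=h(X)$.
\end{corollary}

\begin{proof}
The classes killed in (\ref{conn}) are numerically trivial. Conversely, let $x\sim0$ be homogeneous, and write $x\equiv f_*1$. By Lemma \ref{LN}, Proposition \ref{small} applies with $X'=\Spec k$ and $c=1$. Thus $x=-g_*1+nx'$, with $W$ anisotropic. The first term comes from $X\times W$. The second comes from $X\times\Spec k(t_1^{1/n})$, and $\Spec k(t_1^{1/n})$ is anisotropic.
\end{proof}

So for smooth projective $X$ and $Y$, homotopy classes of maps $M(X)\to M(Y)$ are numerical correspondences in $h(X\times Y)$.

The second construction places a projective scheme inside a smooth variety which numerically retains little else.

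\begin{proposition}\label{hull}
Let $S\to G$ be a morphism from a projective scheme to a smooth projective variety. Let $G_i\to G$ be finitely many morphisms from smooth projective varieties, put $B_i=G_i\times_GS$, and fix an integer $d$. Then there is a factorisation $S\to Y\to G$ such that $Y$ and all $Y_i=G_i\times_GY$ are smooth and projective, and the following holds in every free theory $A^*$ with $nA=0$.
\begin{itemize}
\item[(1)] If $c\in A^*(G_i)$ becomes numerically trivial on every smooth projective variety mapping to $B_i$, then it becomes numerically trivial on $Y_i$.
\item[(2)] Let $R\to B_i$ be a morphism, with $R$ smooth projective of dimension at most $d$. If the push-forward of $y\in A^*(R)$ to $G_i$ is numerically trivial, then so is its push-forward to $Y_i$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $G$ is one of the $G_i$. Embed $S$ in $\PP^{m_0}$ by a large power of an ample line bundle, so that the hyperplane class $\xi$ vanishes modulo $n$ on every $R$ as in (2). Embed $\PP^{m_0}$ linearly in $\PP^m$, where $m-m_0>\dim S$ and $m-1-\dim B_i>d$ for all $i$. Then $S$ is a closed subscheme of $G\times\PP^m$, with ideal $\mathcal I$. Let $H$ be a large power of an ample line bundle on $G\times\PP^m$ such that $\mathcal I\otimes H$ is globally generated, and put $\mathfrak d=H^0(\mathcal I\otimes H)$.

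At a geometric point of $S$, the vanishing of the differential of a section along $\PP^m$ imposes at least $m-m_0$ linear conditions on $\mathfrak d$. Hence a general member of $\mathfrak d$ is smooth over $G$ at all points of $S$. Choose such a member $Y$ by Lemma \ref{gen}, applied to the maps $G_i\times\PP^m\to G\times\PP^m$. Then $Y_i$ is a smooth divisor in $G_i\times\PP^m$ containing $B_i$, and $[Y_i]=c_1(H)\equiv0$.

By localisation and the generalised degree formula \cite{LM}, the $A$-module $A^*(Y_i)$ is generated by two kinds of classes: restrictions from $G_i\times\PP^m$, and classes of smooth projective $R'\to B_i$ with $\dim R'\leq\dim B_i$.

In (1), $c$ pairs to zero with the first kind since $[Y_i]\equiv0$, and with the second kind by assumption. In (2), a class of the first kind restricts on $R$ to a class coming from $G_i$, since $\xi|_R\equiv 0$. So it pairs to zero with $y$. A class of the second kind has codimension greater than $d$, and so restricts to zero on $R$.
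\end{proof}

\section{The Main Theorem}

\subsection{The strategy of the proof}

We compare $E$ with its truncation $E_0$ in the Chow $t$-structure (cf.\ \cite{Bon,BKWX}). Explicitly, start with the $E$-module $E$, cone off all maps from the modules $\Sigma^jM(X)\{i\}$ with $X$ smooth projective and $j>0$, and iterate countably many times. By (\ref{conn}), duality and Corollary \ref{heart}, the resulting map $E\to E_0$ satisfies
\begin{equation}\label{E0}
\Pi_0(E_0\wedge X_+)=\Pi_0M(X)=h(X),\qquad\Pi_j(E_0\wedge X_+)=0\quad(j\ne0)
\end{equation}
for all smooth projective $X$.

\begin{definition}
An $E$-module $N$ is \emph{good} if $\Pi_*N\to\Pi_*(E_0\otimes_EN)$ is surjective.
\end{definition}

Good modules are closed under shifts, twists, retracts and filtered colimits. There is no formal reason for them to be closed under cones.

The first step is to show that $M(X,D)$ is good when $D$ is a strict normal crossing divisor on a smooth projective variety. Here we must lift a numerical class on the initial vertex of a cube of strata, vanishing at the other vertices, to the total fibre of the cube. We pass to projective cones, which kills products of positive codimension. Proposition \ref{small} then represents the class by a variety whose maps to the other vertices are numerically constant. Repeated use of Proposition \ref{hull} makes these maps coherently constant.

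The second step is to obtain every module $E\wedge K$, $K\in SH(k)$, from the modules $M(X,D)$, using only the four operations that preserve goodness.

Finally, we take for $K$ the cone of an element of $\Pi_jM(X)$, $j>0$. The goodness of $E\wedge K$ forces this element to vanish.

\subsection{The proof}

Let $P$ be a finite poset. A diagram of $E$-modules is a functor from $P$ to the $\infty$-category of $E$-modules. A map of diagrams which is null at each vertex need not be null. We do, however, have the following case of the ghost lemma (cf.\ \cite{Chr}).

\begin{lemma}\label{ghost}
A composite of $|P|$ maps of diagrams, each null at every vertex, is null.
\end{lemma}

\begin{proof}
Let $\alpha_!$ be left adjoint to evaluation at $\alpha$. If $\alpha$ is minimal among the vertices where a diagram $K_\bullet$ is non-zero, the cofibre of $\alpha_!K_\alpha\to K_\bullet$ vanishes at $\alpha$ and differs from $K_\bullet$ only at vertices $\geq\alpha$. So every diagram is an iterated extension of $|P|$ diagrams of the form $\alpha_!N$. By adjunction, any map out of $\alpha_!N$ is killed by composition with a map that is null at $\alpha$. The claim follows by induction on the length of the extension.
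\end{proof}

\begin{proposition}\label{key}
Let $S_\bullet\to G_\bullet$ be a morphism of $P$-diagrams of projective schemes, with all $G_\alpha$ smooth. Let $\nu:N_\bullet\to M(S_\bullet)$ be a map of diagrams. Assume that either $\nu$ is an equivalence or all $S_\alpha$ are smooth. Assume also that
\begin{itemize}
\item[$(*)$] for each $\alpha$, the map $N_\alpha\to M(G_\alpha)$ is split injective, and $M(S_\alpha)\to M(G_\alpha)$ factors through it.
\end{itemize}
Then there is a factorisation $S_\bullet\to Z_\bullet\to G_\bullet$, with all $Z_\alpha$ smooth projective, such that $M(Z_\bullet)\to M(G_\bullet)$ factors through $N_\bullet\to M(G_\bullet)$ as a map of diagrams.
\end{proposition}

\begin{proof}
Write $K(G_\bullet)$ for the cofibre of $N_\bullet\to M(G_\bullet)$. Given $\beta\in P$, we construct a factorisation $S_\bullet\to G'_\bullet\to G_\bullet$ such that $S_\bullet\to G'_\bullet$ satisfies the same hypotheses and $K(G'_\bullet)\to K(G_\bullet)$ is null at $\beta$.

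Apply Proposition \ref{hull} to $S_\beta\to G_\beta$, with $d=2\max_\alpha\dim S_\alpha$ and with the following varieties over $G_\beta$: the $G_\alpha$ for $\alpha\leq\beta$; the product $G_\beta\times G_\beta$, via the first projection; and, if the $S_\alpha$ are smooth, the products $S_\alpha\times G_\alpha$ for $\alpha\le\beta$. Let $Y$ be the resulting variety. Put $G'_\alpha=G_\alpha\times_{G_\beta}Y$ for $\alpha\leq\beta$, and $G'_\alpha=G_\alpha$ otherwise. This is a diagram of smooth projective varieties through which $S_\bullet\to G_\bullet$ factors.

Let us check $(*)$ for $G'_\bullet$. Split injectivity is inherited from $G_\bullet$. The second condition needs proof only when $\alpha\le\beta$ and $S_\alpha$ is smooth. Choose $q:M(S_\alpha)\to N_\alpha$ such that $\varphi=id-\nu_\alpha q$ is killed by $M(S_\alpha)\to M(G_\alpha)$. This means that $\varphi\in h(S_\alpha\times S_\alpha)$ pushes forward to zero in $h(S_\alpha\times G_\alpha)$. By Proposition \ref{hull}(2), it pushes forward to zero in $h(S_\alpha\times G'_\alpha)$, as required.

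Let $c\in h(G_\beta\times G_\beta)$ be a projector on $M(G_\beta)$ with kernel $N_\beta$. A morphism $R\to S_\beta\times G_\beta$, with $R$ smooth projective, factors through $R\times G_\beta$. The pull-back of $c$ to $R\times G_\beta$ is the composite
$$
M(R)\to M(S_\beta)\to M(G_\beta)\xrightarrow{c}M(G_\beta),
$$
which is zero by $(*)$. By Proposition \ref{hull}(1), $c$ vanishes in $h(Y\times G_\beta)$. So $M(Y)\to K(G_\bullet)_\beta$ is null. Since $M(Y)\to K(G'_\bullet)_\beta$ is split surjective, $K(G'_\bullet)\to K(G_\bullet)$ is null at $\beta$.

Performing this construction successively for all $\beta$ gives a map of cofibres which is null at every vertex. Repeat the whole process $|P|$ times to obtain $Z_\bullet$. By Lemma \ref{ghost}, $K(Z_\bullet)\to K(G_\bullet)$ is null. Hence so is $M(Z_\bullet)\to K(G_\bullet)$.
\end{proof}

Now let $P$ be a cube with initial vertex $0$, and let $X_\bullet$ be a $P$-diagram of smooth projective varieties and finite morphisms. Let $L$ be a large power of an ample line bundle on the terminal vertex, so that on each $X_\alpha$ it is very ample and $c_1(L)\equiv0$. Consider the projective cones
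$$
C_\alpha=\operatorname{Proj}R_\alpha[t],\qquad R_\alpha=k\oplus\textstyle\bigoplus_{m>0}H^0(X_\alpha,L^m).
$$
They form a diagram of projective schemes, pointed by the vertex $o$. The complement of $o$ is the total space of $L$, with zero section $\{t=0\}$. Let $\rho:\wt C_\alpha=\PP(L\oplus O)\to X_\alpha$ be its projective completion, and $\sigma$ the section at infinity. The map $\wt C_\alpha\to C_\alpha$ contracts this section to $o$. So cdh descent and the Thom class of $L$ on the terminal vertex give an equivalence of diagrams
\begin{equation}\label{thom}
\wt M(C_\bullet)\simeq M(\wt C_\bullet,\sigma X_\bullet)\simeq M(X_\bullet)\{1\}.
\end{equation}
Every class on $\wt C_\alpha$ has the form $w=\rho^*x+\sigma_*x'$. Its image under (\ref{thom}) is $x$, and $\sigma^*w\equiv x$ because $c_1(L)\equiv0$.

\begin{lemma}\label{cone}
There is a morphism $C_\bullet\to Z_\bullet$ to a diagram of smooth projective varieties such that $\wt M(C_\bullet)\to\wt M(Z_\bullet)$ is a split injection of diagrams.
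\end{lemma}

\begin{proof}
The elements of degree one in $R_\alpha[t]$ define a map $C_\alpha\to\PP^{r}$, which embeds $X_\alpha$ in the hyperplane $t=0$. The scheme-theoretic preimage of $X_\alpha$ is the zero section, a Cartier divisor. So the map lifts to $G^\alpha=Bl_{X_\alpha}\PP^r$, and the exceptional divisor $D$ pulls back to the zero section. By transversal base change, the Gysin map of $D$ followed by the projection,
$$
M(G^\alpha)\to M(D)\{1\}\to M(X_\alpha)\{1\},
$$
induces the Thom isomorphism on $\wt M(C_\alpha)$. Together with the structure map, this shows that $M(C_\alpha)\to M(G^\alpha)$ is split injective.

Put $G_\alpha=\prod_{\beta\geq\alpha}G^\beta$, with the projections as transition maps. Proposition \ref{key} applies to $C_\bullet\to G_\bullet$ with $N_\bullet=M(C_\bullet)$. It gives $\iota:C_\bullet\to Z_\bullet$ and a map $\theta:M(Z_\bullet)\to M(C_\bullet)$ over $M(G_\bullet)$. Since $M(C_\alpha)\to M(G_\alpha)$ is split injective, $\theta\iota$ is homotopic to the identity at each vertex. So it is an equivalence of diagrams. Finally, the base point splits off naturally from both diagrams.
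\end{proof}

The next statement is the central one.

\begin{proposition}\label{cube}
Suppose that $z\in h(X_0)$ maps to zero in $h(X_\alpha)$ for all $\alpha>0$. Then $z$ maps to zero in $\Pi_0\lim_{\alpha>0}M(X_\alpha)$. Equivalently, it lifts to the total fibre of the cube $M(X_\bullet)$.
\end{proposition}

\begin{proof}
We may assume that $z$ is represented by $Y\to X_0$, with $Y$ smooth, projective and equidimensional. Take $Z_\bullet$ as in Lemma \ref{cone}, and let $f$ be the composite
$$
\wt Y=Y\times_{X_0}\wt C_0\longrightarrow\wt C_0\xrightarrow{\ \phi\ }Z_0 .
$$
By (\ref{thom}), the class of $f_*1$ in $\Pi_0\wt M(Z_0)$ is the image of $z$. For $\alpha>0$, let $c_\alpha\in\Omega^*(Z_0\times Z_\alpha)$ be the graph of $Z_0\to Z_\alpha$ minus the graph of the constant map to $o$. We claim that
\begin{equation}\label{claim}
c_\alpha\cdot(f_*\gamma\times1)\sim0\quad\text{for every Chern polynomial $\gamma$ of $\wt Y$.}
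\end{equation}

Let $w=\rho^*x+\sigma_*x'$ be the push-forward of $\gamma$ to $\wt C_0$. On the section at infinity, $T_{\wt Y}$ restricts to $T_Y\oplus L^{-1}$. So $x\equiv\sigma^*w$ is congruent to the push-forward of a Chern polynomial of $Y$. By Lemma \ref{LN}, applied to $Y\to X_\alpha$, the class $x$ vanishes in $h(X_\alpha)$.

The class $c'=(\phi\times id)^*c_\alpha$ restricts to zero on $\sigma X_0\times Z_\alpha$, since $\phi\sigma$ is the constant map to $o$. Therefore $c'$ is congruent to a push-forward from $\sigma X_0\times Z_\alpha$. It follows that
$$
c_\alpha\cdot(f_*\gamma\times1)=(\phi\times id)_*\big(c'\cdot(w\times1)\big)\equiv[o]\times y
$$
for some $y\in\Omega^*(Z_\alpha)$. Projecting to $Z_\alpha$ shows that $y$ is congruent to the image of $w$ under the correspondence $c'$. This correspondence is the composite
$$
M(\wt C_0)\to\wt M(C_0)\to\wt M(C_\alpha)\to\wt M(Z_\alpha)\subset M(Z_\alpha).
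$$
The first arrow sends $w$ to $x$, and the second kills $x$. Hence $y\sim0$, which proves (\ref{claim}).

Apply Proposition \ref{small} with $X'=\coprod_{\alpha>0}Z_\alpha$ and $c=(c_\alpha)$. We get $g:W\to Z_0$ with $g_*1\equiv-f_*1$, such that for every $\alpha>0$ the map $M(W)\to M(Z_\alpha)$ factors through $M(o)$.

Now use Proposition \ref{key} on the poset $P\setminus\{0\}$. As the source take the constant diagram $W\sqcup\{o\}$, as the target take $Z_\bullet$, and as $N_\bullet$ take the constant diagram $M(o)$. We conclude that the map from the constant diagram $M(W)$ to $\wt M(Z_\bullet)|_{P\setminus\{0\}}$ is null. That is, the composite
$$
M(W)\to\wt M(Z_0)\to\lim_{\alpha>0}\wt M(Z_\alpha)
$$
is null. So $f_*1$ vanishes in the limit. By Lemma \ref{cone} and (\ref{thom}), the map from $\lim_{\alpha>0}M(X_\alpha)\{1\}$ to this limit is split injective, and the result follows.
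\end{proof}

\begin{corollary}\label{snc}
If $D$ is a strict normal crossing divisor on a smooth projective variety $X$, then $M(X,D)$ is good.
\end{corollary}

\begin{proof}
Let $X_{(s)}$, $s\geq-1$, be the augmented \v Cech nerve of $\coprod D_l\to X$, where the $D_l$ are the components of $D$. Its terms are smooth and projective, and its face maps $d_i$ are finite. By descent, $M(X,D)$ is the cofibre of $|M(X_{(\bullet)})|\to M(X)$. By (\ref{E0}), the group $\Pi_{a+1}(E_0\otimes_EM(X,D))$ is the $a$-th homology of the augmented complex $h(X_{(\bullet)})$.

For $a=-1$, every class comes from $\Pi_0M(X)$. For $a\geq0$, the normalisation theorem for simplicial abelian groups represents any class by some $z\in h(X_{(a)})$ with $d_{i*}z=0$ for all $i$.

Consider the cube $I\mapsto M(X_{(|I|-1)})$, indexed by the subsets of $\{0,\ldots,a\}$ under reverse inclusion. By Proposition \ref{cube}, $z$ lifts to $\Pi_0$ of its total fibre, which is $\Pi_{a+1}$ of its total cofibre. The total cofibre maps naturally to $M(X,D)$. After applying $E_0\otimes_E-$, this map is computed by the chain map given by the sums $\bigoplus_{|I|=s+1}h(X_{(s)})\to h(X_{(s)})$, which is the identity for $s=a$. So our lift gives an element of $\Pi_{a+1}M(X,D)$ mapping to $\pm[z]$.
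\end{proof}

We turn to the second step. Deformation to the normal cone lets us replace an open pair by a projective one.

\begin{lemma}\label{open}
Let $R$ be smooth and projective, and let $D'+B$ be a reduced strict normal crossing divisor on $R$. Then $M(R\setminus B,D'\setminus B)$ is a retract of a shift of some $M(X,D)$ as in Corollary \ref{snc}. In particular, it is good.
\end{lemma}

\begin{proof}
We use the six operations for $MGL$-modules \cite{CD}, and write $\one$ for the unit over any base. Let $i_l:B_l\to R$, $1\le l\le r$, be the components of $B$. Let $j_l$, $j$ and $j'$ be the inclusions of the complements of $B_l$, $B$ and $D'$. By purity, $j_{l*}\one$ is the cofibre of the Gysin map $\delta_l:i_{l*}\one\{-1\}\to\one$.

Let $g:Bl_{B_l\times0}(R\times\PP^1)\to R$ be the projection. Let $R_0,R_1,R_\infty\cong R$ be the strict transforms of the fibres over $0,1,\infty$. Let $f_l:V_l\to R$ be the restriction of $g$ to the complement of $R_0\sqcup R_\infty$. The unit and the Gysin maps of $R_1$ and of the exceptional divisor give a map
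$$
\one\oplus\one\{-1\}\oplus i_{l*}\one\{-1\}\longrightarrow g_*\one .
$$
It is an equivalence, by the projective bundle and blow-up formulas applied over each smooth $R$-scheme. In these terms, restriction to $R_\infty$ is $(id,0,0)$. Restriction to $R_0$ is $(id,0,\delta_l)$, since the exceptional divisor meets $R_0$ transversally in $B_l$. The fibre of this pair of restrictions is therefore
$$
f_{l!}\one\simeq\one\{-1\}\oplus\Sigma^{-1}j_{l*}\one .
$$

Let $f:V\to R$ be the fibre product over $R$ of $V_1,\ldots,V_r$ and $R\setminus D'$. Locally, $V$ is given by equations $u_lw_l=s_l$, where $s_l$ is an equation of $B_l$ and $u_l,w_l$ are new variables. So $V$ is smooth and quasi-projective. By the K\"unneth formula, $\Sigma^rf_!\one$ has the direct summand
$$
F=j_{1*}\one\otimes\cdots\otimes j_{r*}\one\otimes j'_!\one .
$$
The Gysin triangles and induction on $r$ show that $\bigotimes_lj_{l*}\one\simeq j_*\one$, and that the formation of this object commutes with restriction to any intersection $D'_I$ of components of $D'$. Also, $j'_!\one$ is the total fibre of the cube formed by the direct images of the units of the $D'_I$. Hence the direct image of $F$ on $\Spec k$ is the dual of the $MGL$-motive of the pair $(R\setminus B,D'\setminus B)$.

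The direct image of $f_!\one$ on $\Spec k$ is the dual of the $MGL$-motive of $(X,D)$, where $X$ is a smooth projective compactification of $V$ with strict normal crossing boundary $D$. Both motives are dualisable. It remains to dualise and tensor with $E$.
\end{proof}

\begin{proposition}\label{all}
For every $K\in SH(k)$, the module $E\wedge K$ is good.
\end{proposition}

\begin{proof}
First let $K=T_+$, with $T$ an affine scheme of finite type. Embed $T'=T\sqcup\Spec k$ as a nowhere dense closed subscheme of $\Aff^m$. Then $\Sigma M(T)\simeq M(\Aff^m,T')$. Take a log resolution $R\to\PP^m$ of the union of $T'$ and the hyperplane at infinity, which is an isomorphism outside this union. Let $B$ be the reduced preimage of the hyperplane, and let $D'$ consist of the remaining components of the total preimage. By cdh descent, $M(\Aff^m,T')\simeq M(R\setminus B,D'\setminus B)$. This is good by Lemma \ref{open}.

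Next let $K=\colim_{\alpha\in P}U_{\alpha+}$, where $U_\bullet$ is a diagram of smooth affine varieties over a finite poset. We show that $K\simeq T_+$ for an affine $T$ of finite type. We construct inductively a diagram $U'_\bullet$ over $U_\bullet$ with $U'_\alpha=U_\alpha\times\Aff^{m_\alpha}$. For a downward closed subset $P'$ on which $U'_\bullet$ is already defined, let $T_{P'}$ be its colimit in affine schemes. Choose $U'_\alpha$ by lifting the map $T_{<\alpha}\to U_\alpha$ to a closed embedding $T_{<\alpha}\to U_\alpha\times\Aff^{m_\alpha}$. If $\alpha$ is maximal in $P'$, then
$$
T_{P'}=T_{P'\setminus\{\alpha\}}\sqcup_{T_{<\alpha}}U'_\alpha .
$$
By induction, this is a push-out of two closed embeddings. So it is of finite type, and it is the union of these two closed subschemes, meeting in $T_{<\alpha}$. The same push-out formula holds for colimits over $P'$ in $SH(k)$. Descent and homotopy invariance now give $(T_P)_+\simeq K$.

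Finally, any $K$ is a sequential colimit of twists of suspension spectra of pointed motivic spaces $\mathcal K$, and $\Sigma^\infty\mathcal K$ is a retract of $\Sigma^\infty\mathcal K_+$. A motivic space is the colimit of a diagram of smooth affine varieties. By cofinality, this diagram can be taken to be indexed by a poset \cite[Section 4.2.3]{Lur}. Its colimit is the filtered colimit of the colimits over finite subposets. So the general case follows from the preceding one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{conn}) and Corollary \ref{heart}, it remains to show that every map of spectra $u:S^{2i+j,i}\to M(X)$ with $j>0$ is null. Let $K$ be its cofibre in $SH(k)$.

We have $E_0\wedge E\simeq E_0\wedge MGL$, which is a sum of twists of $E_0$. So $\Pi_j(E_0\wedge M(X))=0$ by (\ref{E0}). Consequently $1\in\pi_{0,0}E_0$ is the boundary of an element of $\pi_{2i+j+1,i}(E_0\wedge K)$. By Proposition \ref{all}, this element lifts to $E\wedge K$. Since $\pi_{0,0}E=\pi_{0,0}E_0$, the boundary of the lift is $1\in\pi_{0,0}E$.

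By exactness, $1\wedge u$ is zero in $\Pi_j(E\wedge M(X))$. Applying the action map $E\wedge M(X)\to M(X)$ gives $u=0$.
\end{proof}

\section{Applications}

\subsection{Isotropic cobordism motives}

Let $Chow^Q_{Num}(k)$ be the category of Chow motives of the theory $Q^*_{Num}$ \cite[Section 5.1]{V}.

\begin{corollary}\label{cor-cat}
The triangulated category of compact $MGL_{iso}$-modules is equivalent to $K^b(Chow^Q_{Num}(k))$.
\end{corollary}

\begin{proof}
The modules $M(X)\{i\}$, with $X$ smooth projective, are compact generators. By Theorem \ref{main} and duality, the mapping spectra between them are concentrated in degree zero, where they are the groups of numerical correspondences. The claim follows from Morita theory \cite{SS}.
\end{proof}

\subsection{Free theories}

The $\LL$-module $h(X)$ is finitely generated, because cobordism modulo integral numerical equivalence is \cite{BaP}. Choose homogeneous generators $y_1,\ldots,y_r$, in order of non-decreasing dimension, and put
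$$
N_s=\{x\in h(X)\mid \la x,y_1\ra=\cdots=\la x,y_s\ra=0\text{ in }Q\}.
$$
Thus $N_0=h(X)$ and $N_r=0$.

\begin{lemma}\label{filt}
Pairing with $y_s$ identifies $N_{s-1}/N_s$ with $I_s/J$, for an invariant ideal $I_s\supset J$.
\end{lemma}

\begin{proof}
By Lemma \ref{LN}, $\sop'$ acts on $N_0$. Suppose that it preserves $N_{s-1}$. For dimension reasons, the coefficients of $\sop y_s-y_s$ are combinations of $y_1,\ldots,y_{s-1}$. So (\ref{RR}) gives $\sop\la x,y_s\ra=\la\sop'x,y_s\ra$ for $x\in N_{s-1}$. Hence the image of $\la-,y_s\ra:N_{s-1}\to Q$ is invariant, and its kernel $N_s$ is preserved by $\sop'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-free}]
Since the ideals $\deg\Omega_*(Y)$ are invariant, $A$-anisotropy is the same as $Q$-anisotropy. So (\ref{conn}) and Corollary \ref{heart} give
\begin{equation}\label{Aiso}
A^*_{iso}(X)=h(X)\otimes_\LL A .
\end{equation}

Assume the injectivity condition, and let $x\in h(X)\otimes A$ be numerically trivial. Suppose that $x$ comes from $x'\in N_{s-1}\otimes A$. The image of $x'$ in $(I_s/J)\otimes A\subset A$ is $\la x,y_s\ra=0$. So $x$ comes from $N_s\otimes A$. By induction, $x=0$.

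Conversely, assume that $A^*_{iso}=A^*_{Num}$, and let $\sum a_l\otimes\lambda_l$ lie in the kernel of $(I/J)\otimes A\to A$. Apply Corollary \ref{heart} to the ideal $I$ and to $\Spec k$. It gives a smooth projective $S$ with $\deg\Omega_*(S)\subset I$, and classes $z_l\in\Omega_*(S)$ of degree $a_l$. Apply Proposition \ref{hull} with $G=G_1=\Spec k$ and $d=\dim S$. Part (1), for the theory with coefficients $\LL/I$ and for $c=1$, shows that $\deg\Omega_*(Y)\subset I$. By part (2), the image of $\sum z_l\otimes\lambda_l$ in $A^*(Y)$ is numerically trivial. So it vanishes in $h(Y)\otimes A$. Applying $\deg:h(Y)\to I/J$, we get $\sum a_l\otimes\lambda_l=0$.
\end{proof}

Fix a prime $p$. Choose polynomial generators $x_l$ of $\LL$, with $\dim x_l=l$, such that all Chern numbers of $v_i=x_{p^i-1}$ are divisible by $p$. Put $x_0=v_0=p$ and $v_\infty=1$. By Landweber \cite{Lan}, the ideals $I(p,m)=(v_i\mid i<m)$, $1\leq m\leq\infty$, are invariant, and an invariant ideal strictly containing $I(p,m)$ contains a power of $v_m$. For a given $m$, we may adjust the other generators by multiples of powers of $v_m$ so that the coefficient ring of Morava K-theory is
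$$
K(m)=\LL/(x_l\mid l\neq p^m-1)[v_m^{-1}].
$$
Here $K(\infty)=\FF_p$ and $K(\infty)^*=\Ch^*$.

\begin{example}\label{ex}
(1) For $A=K(m)$ we have $J=I(p,m)$, and each $(I/J)[v_m^{-1}]$ is either zero or $Q[v_m^{-1}]$. So the criterion holds, and we recover \cite[Theorems 4.12 and 4.17]{V}.

(2) The criterion holds for the quotient of any Landweber exact algebra $A'$ by a non-zero invariant ideal of $\LL$, since $\Tor^\LL_1(\LL/I,A')=0$. For instance, it holds for $K_0$ modulo any positive integer.

(3) It fails for the connective Morava K-theory $A=\FF_p[v_m]$, $m<\infty$. For $I=I(p,m+2)$, the element $v_{m+1}\otimes1$ is non-zero and lies in the kernel.
\end{example}

\subsection{Motivic cohomology and Morava K-theories}

Let $a_1,a_2,\ldots$ be a finite or infinite regular sequence of homogeneous elements of $\LL$, and let $v\in\LL$ be homogeneous. Put $A=\LL/(a_1,a_2,\ldots)[v^{-1}]$, and let $\mathbf A=MGL/(a_1,a_2,\ldots)[v^{-1}]$ be the corresponding spectrum.

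\begin{theorem}\label{tor}
For every non-zero invariant ideal $J$ and every smooth projective $X$,
$$
(\Upsilon\wedge\mathbf A)^{2b-j,b}(X)\cong\Tor_j^\LL(Q^*_{Num}(X),A)^b ,
$$
where the superscript $b$ on the right denotes codimension.
\end{theorem}

\begin{proof}
The module $E/(a_1,\ldots,a_r)$ is the total cofibre of a cube of twists of $E$. By Theorem \ref{main}, the spectral sequence of this cube has only one non-zero row, which is the Koszul complex of $a_1,\ldots,a_r$ with coefficients in $h(X)$. Pass to the colimit over $r$ and invert $v$.
\end{proof}

Let $\mathbf K(m)$ be the spectrum corresponding to $K(m)$, and put $\mathbf K(m)_{iso}=\Upsilon\wedge\mathbf K(m)$, where $J=I(p,m)$.

\begin{corollary}\label{cor-K}
For $1\leq m\leq\infty$ and smooth projective $X$, there is an isomorphism of $K(m)$-modules
$$
\mathbf K(m)_{iso}^{*,*}(X)\cong K(m)^*_{Num}(X)\otimes_{\FF_p}\Lambda_{\FF_p}(r_i\mid 0\leq i<m),
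$$
where $r_i$ has bidegree $(1-2p^i,1-p^i)$.
\end{corollary}

\begin{proof}
By Lemma \ref{filt} and Landweber's theorem, $h(X)[v_m^{-1}]$ is a free $Q[v_m^{-1}]$-module of finite rank. In the Koszul complex, the $v_i$ with $i<m$ act on it by zero, and the remaining elements form a regular sequence. So the homology is $(h(X)\otimes_\LL K(m))\otimes\Lambda(r_i\mid i<m)$. Now use (\ref{Aiso}) and Example \ref{ex}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-H}]
Take $J=I(p,\infty)$, so that anisotropy means $p$-anisotropy. By \cite{RO}, $DM(k/k;\FF_p)$ is the category of modules over $\Upsilon\wedge H\FF_p$. By the Hopkins--Morel--Hoyois theorem \cite{Hoy}, $H\FF_p$ is the tensor product over $MGL$ of the modules $MGL/x_l$, $l\geq0$. So the additive statement is the case $m=\infty$ of Corollary \ref{cor-K}.

An $MGL$-linear map from this tensor product to $H\FF_p$ extending the unit is unique, because $H^{a,b}(\Spec k;\FF_p)=0$ for $a<0$, $b\leq0$. So the equivalence is the product, in the ring $H\FF_p$, of the maps $MGL/x_l\to H\FF_p$. As $v_i=0$ in $\Pi_0E$, we have $E/v_i\simeq E\oplus\Sigma^{2p^i-1,p^i-1}E$. Let $r_i$ be the image of the generator of the second summand. Then $H^{*,*}_{iso}(X;\FF_p)$ is free over its subring $\Ch^*_{Num}(X)$, on the products of distinct $r_i$.

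The $r_i$ anticommute, since their first degrees are odd. Also $r_i^2=0$: the equation $2p^i=p^s+p^t$ has no solution with $s\neq t$, so the cohomology of the point vanishes in that bidegree. This gives the ring structure.

Finally, $\Ch^*_{Num}(X)$ is finite, and only finitely many products of distinct $r_i$ have a given weight. So every $H^{a,b}_{iso}(X;\FF_p)$ is finite. By duality, so are the Homs between shifts and twists of motives of smooth projective varieties. These objects generate the compact ones as a thick subcategory, and finiteness of Homs in all degrees is preserved by cones and retracts. This proves Conjecture \ref{conj}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKWX} T.~Bachmann, H.~J.~Kong, G.~Wang, Z.~Xu, \emph{The Chow $t$-structure on the $\infty$-category of motivic spectra}, Ann. of Math. \textbf{195} (2022).

\bibitem{BaP} A.~Banerjee, J.~Park, \emph{On numerical equivalence for algebraic cobordism}, arXiv:1312.1787.

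\bibitem{Bon} M.~Bondarko, \emph{Weight structures vs.\ $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory \textbf{6} (2010).

\bibitem{Chr} J.~D.~Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts and skeleta}, Adv. Math. \textbf{136} (1998).

\bibitem{CD} D.-C.~Cisinski, F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem{Deg} F.~D\'eglise, \emph{Around the Gysin triangle II}, Doc. Math. \textbf{13} (2008).

\bibitem{DV} P.~Du, A.~Vishik, \emph{On the Balmer spectrum of the Morel--Voevodsky category}, arXiv:2309.09077.

\bibitem{Hoy} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology}, J. Reine Angew. Math. \textbf{702} (2015).

\bibitem{Lan} P.~Landweber, \emph{Annihilator ideals and primitive elements in complex bordism}, Illinois J. Math. \textbf{17} (1973).

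\bibitem{Lev} M.~Levine, \emph{Comparison of cobordism theories}, J. Algebra \textbf{322} (2009).

\bibitem{LM} M.~Levine, F.~Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem{Lur} J.~Lurie, \emph{Higher topos theory}, Princeton University Press, 2009.

\bibitem{RO} O.~R\"ondigs, P.~A.~{\O}stv{\ae}r, \emph{Modules over motivic cohomology}, Adv. Math. \textbf{219} (2008).

\bibitem{SS} S.~Schwede, B.~Shipley, \emph{Stable model categories are categories of modules}, Topology \textbf{42} (2003).

\bibitem{Tan} F.~Tanania, \emph{Cellular objects in isotropic motivic categories}, arXiv:2102.04732.

\bibitem{Iso} A.~Vishik, \emph{Isotropic motives}, arXiv:1904.09263.

\bibitem{V} A.~Vishik, \emph{Isotropic and numerical equivalence for Chow groups and Morava K-theories}, arXiv:2307.15148.

\bibitem{VPS} A.~Vishik, \emph{Varieties and pure symbols}, arXiv:2509.00592.

\bibitem{Vpp} A.~Vishik, \emph{On the $p$-primary and $p$-adic cases of the Isotropy Conjecture}, arXiv:2601.07947.

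\bibitem{VBP} A.~Vishik, \emph{On the numerical triviality of $BP$-cycles}, arXiv:2601.07955.

\bibitem{Voe} V.~Voevodsky, \emph{Unstable motivic homotopy categories in Nisnevich and cdh-topologies}, J. Pure Appl. Algebra \textbf{214} (2010).

\end{thebibliography}

\end{document}
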